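\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\so}{{\mathcal O}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}
\title{Zero-cycles on cubic threefolds over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

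\begin{abstract}
We show that, over every $p$-adic field, there are smooth cubic threefolds whose Chow group of zero-cycles of degree zero does not vanish. This settles a question left open by the work of Madore and of Colliot-Th\'el\`ene--Pirutka. We obtain the same result for smooth intersections of two quadrics in $\PP^5$, and for Fano complete intersections of every dimension $\geq 3$. The cycles involved are orthogonal to the Brauer group and have trivial class in \'etale cohomology. We detect them by a reciprocity law for truncated valuations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix a finite extension $K$ of $\Q_p$. We write $\so_K$ for its ring of integers, $\pi$ for a uniformizer, $k$ for the residue field, and $q$ for the cardinality of $k$. If $X$ is a projective variety over a field, $A_0(X)\subset \CH_0(X)$ is the group of zero-cycles of degree zero modulo rational equivalence.

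\subsection{Statement of the main results}
\subsubsection{Cubic threefolds}
For $X$ smooth and projective over $K$, the usual way to prove that a zero-cycle is not trivial is to use the pairing
\begin{equation}\label{pairing}
A_0(X)\times \Br(X)/\Br(K)\to \Q/\Z .
\end{equation}
If $X$ is a cubic surface, or any geometrically rational surface, this pairing has no kernel on the left, by a theorem of Colliot-Th\'el\`ene \cite{CT1}, and $A_0(X)$ can be nonzero. If $X$ is a smooth cubic hypersurface of dimension $\geq 3$, then $\Br(X)=\Br(K)$ and the pairing gives nothing. It has been an open question whether $A_0(X)$ is always zero in that case; see \cite{Ma2}, \cite{CTP}, and the surveys \cite{CT2}, \cite{CT3}. Our first result is that it is not.

\begin{theorem}\label{main1}
Let $A\in\so_K[x_1,x_2,x_3]$ be a cubic form which defines a smooth curve over $K$ and whose reduction has no nontrivial zero in $k^3$. Let $X\subset\PP^4_K$ be the smooth cubic threefold
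$$
A(x_1,x_2,x_3)+\pi\, y_1y_2(y_1+y_2)=0 .
$$
Then there is a homomorphism $\CH_0(X)\to\Z/3$ which takes three distinct values at the three points of $X$ on the line $x_1=x_2=x_3=0$. In particular, $A_0(X)$ surjects onto $\Z/3$, and $X(K)$ has at least three $R$-equivalence classes.
\end{theorem}

Such forms $A$ exist for every $K$, with no restriction on $p$.

\begin{example}\label{explicit}
The theorem applies, over $\Q_2$, to the threefold
$$
x_1^3+x_2^3+x_3^3+x_1^2x_2+x_2^2x_3+x_3^2x_1+x_1x_2x_3+2\,y_1y_2(y_1+y_2)=0 .
$$
\end{example}

Several vanishing theorems were known. Koll\'ar and Szab\'o \cite{KS} proved that $A_0(X)=0$ if $X$ has good, separably rationally connected reduction; for cubics see also Madore \cite{Ma1}. Madore \cite{Ma2} proved that $A_0(X)=0$ for cubics of dimension $\geq 10$, whatever their reduction.

Two results come close to Theorem \ref{main1}. Madore \cite{Ma2} found a smooth cubic threefold with $A_0(X)\neq 0$ over $\C((s))((t))$. Colliot-Th\'el\`ene and Pirutka \cite{CTP} found smooth cubic threefolds over $K$ such that $A_0(X_F)\neq0$ for \emph{some} extension $F$ of $K$. They lift a singular cubic over $k$, given by the sum of a norm form and a split binary cubic, whose desingularization has a nontrivial Brauer group. The cycles which that Brauer group detects live over transcendental extensions of $k$, so the specialization argument says nothing about $A_0(X)$ itself. Our equation is a variant of theirs, and cubics of this shape go back to Colliot-Th\'el\`ene--Salberger \cite{CTS}. What we add is an invariant which is defined on the smooth variety, over $K$ itself.

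\subsubsection{Other complete intersections}
The same invariant applies to intersections of quadrics.

\begin{theorem}\label{main2}
For every $r\geq 2$, there is a smooth complete intersection $X\subset\PP^{2r+1}_K$ of $r$ quadrics with two rational points whose difference is nonzero in $A_0(X)/2$.
\end{theorem}

These are Fano varieties of dimension $r+1$. For $r=2$ they are geometrically rational threefolds of geometric Picard rank one. Zero-cycles and $R$-equivalence on intersections of two quadrics were studied by Colliot-Th\'el\`ene--Sansuc--Swinnerton-Dyer \cite{CSS} and, through quadric fibrations, by Parimala--Suresh \cite{PS}. Their vanishing theorems concern larger dimensions.

For hypersurfaces of higher degree we get larger groups.

\begin{theorem}\label{main3}
Let $\ell$ be a prime, and let $n,d,s$ be positive integers such that $3\leq n\leq \ell^s$ and $\ell^s$ divides $d$. There is a smooth hypersurface $X\subset\PP^{n+1}_K$ of degree $d$ such that $A_0(X)$ surjects onto
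$$(\Z/\ell)^{\min(d,\,q+1)-2}.$$
\end{theorem}

The case $n=d=\ell^s$ gives Fano hypersurfaces. The case $n=3$ shows that there are smooth threefolds in $\PP^4_K$ with $A_0(X)\neq 0$ in every degree $d\geq 3$. In Theorems \ref{main2} and \ref{main3}, the conclusion holds on a nonempty $p$-adic open subset of the space of equations.

\subsubsection{Consequences}
None of these cycles is visible in cohomology.

\begin{corollary}\label{cor1}
Let $X$ be one of the varieties above, let $n$ be its dimension, and set $\ell=3$ in Theorem \ref{main1} and $\ell=2$ in Theorem \ref{main2}. The left kernel of \eqref{pairing} is all of $A_0(X)$, and it is not $\ell$-divisible. The cycle class map
$$\CH_0(X)/\ell^m\to H^{2n}_{\text{\rm \'et}}(X,\mu_{\ell^m}^{\otimes n})$$
is not injective for any $m\geq1$.
\end{corollary}

The first varieties for which the Brauer group fails to detect $A_0(X)$ modulo its divisible part were quadric fibrations, constructed by Parimala--Suresh \cite{PS}. Esnault--Wittenberg \cite{EW} give positive results for surfaces, as well as further counterexamples.

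\begin{corollary}\label{cor2}
Over every number field there is a smooth cubic threefold with three rational points, no two of which are rationally equivalent.
\end{corollary}

\begin{remark}
We do not determine the exact order of $A_0(X)$ in these examples. We also do not know whether $A_0(X)$ can be nonzero for smooth $p$-adic cubics of dimension between $4$ and $9$.
\end{remark}

\subsection{Sketch of the proofs}
Consider the threefold of Theorem \ref{main1}, and let $K'$ be the unramified cubic extension of $K$. If $A$ were exactly the norm form of $K'/K$, then $X$ would be singular and the cyclic algebra $(K'/K,t)$, with $t=y_1/y_2$, would be unramified. Up to normalization, its value at a closed point $P$ is $\deg(P)\,v(t(P))$ modulo $3$. On the smooth variety this algebra is ramified. We keep its values, but truncate the valuation: for integers $a<b$, we set
$$
\varphi(P)=\deg(P)\cdot\min\big(b,\max(a,v(t(P)))\big)\in\Z/3 .
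$$

We have to show that $\varphi$ kills the divisor of a function $f$ on a curve $C\to X$. We push this divisor to $\PP^1$ by $t$ and apply Jensen's formula. This expresses $\varphi(\dv f)$ through the Gauss valuations of the norm of $f$ on the two circles $v(t)=a$ and $v(t)=b$. So it is enough that all valuations of $K(C)$ above these two circles have residue degree divisible by $3$.

For $a=-2$ and $b=2$, the equation of $X$ forces the reduction of $t/\pi^a$, or of $t/\pi^b$, to be a norm from a constant cubic extension, and the degree of such a function is a multiple of $3$. This last step uses the equation only modulo a power of $\pi$, which is why the invariant survives the smoothing although the Brauer class does not.

\subsubsection{Notation and conventions}
The valuation $v$ of $K$ is normalized by $v(\pi)=1$ and extended to $\overline K$. On $\PP^1(\overline K)$ we set $v(0)=+\infty$ and $v(\infty)=-\infty$. Conjugate points have the same valuation, so $v$ is defined on closed points of $\PP^1_K$. Degrees of closed points are taken over $K$.

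A \emph{valued extension} of $K$ is a field $F\supset K$ with a discrete valuation $w:F^\times\to\Q$ which extends $v$. It need not be algebraic or complete. For a vector $x=(x_i)$ with entries in $F$, we put $w(x)=\min_i w(x_i)$.

\section{A reciprocity law}
In this section we attach a character of $\CH_0(X)$ to a rational function on $X$ which satisfies a norm condition on two circles. We fix a prime $\ell$, possibly equal to $p$, and we let $k'$ be the extension of $k$ of degree $\ell$.

\subsection{Inert fields}
\begin{definition}
A field $\kappa\supset k$ is \emph{inert} if $\kappa':=\kappa\otimes_kk'$ is a field. We then write $\Nm:\kappa'\to\kappa$ for the norm. A valued extension of $K$ is \emph{inert} if its residue field is inert. A closed point $P$ of a $K$-variety is \emph{inert} if $(K(P),v)$ is inert.
\end{definition}

As $k'/k$ is Galois of prime degree, $\kappa$ fails to be inert exactly when it contains a copy of $k'$.

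\begin{lemma}\label{points}
Let $P$ be a closed point and let $\gamma\in v(K(P)^\times)$. Then $\deg(P)\gamma$ is an integer, and this integer is divisible by $\ell$ if $P$ is not inert.
\end{lemma}
\begin{proof}
If $e$ and $f$ are the ramification index and the residue degree of $K(P)/K$, then $\deg(P)=ef$ and $\gamma\in\frac1e\Z$. If $P$ is not inert, then $\ell$ divides $f$.
\end{proof}

\begin{lemma}\label{degree}
Let $u$ be transcendental over $k$ and let $\kappa$ be a finite extension of $k(u)$. Assume that $\kappa$ is not inert, or that $\kappa$ is inert and $u\in k^\times\cdot\Nm(\kappa'^\times)$. Then $\ell$ divides $[\kappa:k(u)]$.
\end{lemma}
\begin{proof}
In the first case $\kappa$ contains $k'(u)$, which has degree $\ell$ over $k(u)$. In the second case we use the formula
$$
[\kappa:k(u)]=\sum_{\ord_{\mathfrak p}(u)>0}\ord_{\mathfrak p}(u)\,[\kappa(\mathfrak p):k],
$$
where $\mathfrak p$ runs over the places of the function field $\kappa$, and $\kappa(\mathfrak p)$ is the residue field. If $\kappa(\mathfrak p)$ is not inert, then $\ell$ divides $[\kappa(\mathfrak p):k]$. If $\kappa(\mathfrak p)$ is inert, then $\mathfrak p$ has a single extension to $\kappa'$, and this extension is unramified. Hence $\ord_{\mathfrak p}(\Nm z)\in\ell\Z$ for all $z\in\kappa'^\times$, and $\ell$ divides $\ord_{\mathfrak p}(u)$. So every term of the sum is a multiple of $\ell$.
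\end{proof}

\subsection{Jensen's formula}
Let $T$ be the coordinate on $\PP^1_K$. For $c\in\Z$, let $v_c$ be the Gauss valuation of $K(T)$ given by
$$v_c\Big(\sum_i\lambda_iT^i\Big)=\min_i\,(v(\lambda_i)+ic).$$
Its value group is $\Z$. Its residue field is $k(u)$, where $u$ is the class of $\pi^{-c}T$.

Fix integers $a<b$. For $\gamma\in[-\infty,+\infty]$, set
$$\langle\gamma\rangle=\min(b,\max(a,\gamma)).$$
The next lemma is the classical Jensen formula for an annulus.

\begin{lemma}\label{jensen}
For $h\in K(T)^\times$, we have
$$
\sum_{R}\ord_R(h)\deg(R)\,\langle v(R)\rangle=v_b(h)-v_a(h),
$$
where $R$ runs over the closed points of $\PP^1_K$.
\end{lemma}
\begin{proof}
Both sides are additive in $h$ and vanish on constants. So we may assume that $h$ is a monic polynomial, with roots $\alpha_j\in\overline K$. Since $\langle v(\infty)\rangle=a$, the left side is $\sum_j(\langle v(\alpha_j)\rangle-a)$. On the other side, $v_c(h)=\sum_j\min(c,v(\alpha_j))$. We conclude by the identity $\min(b,\gamma)-\min(a,\gamma)=\langle\gamma\rangle-a$.
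\end{proof}

\subsection{Characters of the Chow group}
Let $X$ be a projective $K$-scheme, $U\subset X$ an open subscheme, and $t:U\to\PP^1_K$ a morphism. For a closed point $P$ of $X$, define $\varphi(P)\in\Z/\ell$ by
\begin{equation}\label{defphi}
\varphi(P)=\begin{cases}\deg(P)\,\langle v(t(P))\rangle \bmod \ell&\text{if $P\in U$,}\\ 0&\text{if $P\notin U$.}\end{cases}
\end{equation}
The number $\langle v(t(P))\rangle$ lies in $v(K(P)^\times)$, so this makes sense by Lemma \ref{points}. We extend $\varphi$ to zero-cycles by linearity.

\begin{proposition}\label{key}
Assume that:

{\rm (H1)} every inert closed point of $X$ lies in $U$;

{\rm (H2)} if $c\in\{a,b\}$, if $(F,w)$ is an inert valued extension of $K$ with residue field $\kappa$, and if $Q\in U(F)$ satisfies $w(t(Q))=c$, then the residue class of $\pi^{-c}t(Q)$ belongs to $k^\times\cdot\Nm(\kappa'^\times)$.

\noindent Then $\varphi$ induces a homomorphism $\CH_0(X)\to\Z/\ell$.
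\end{proposition}
\begin{proof}
Let $\nu:C\to X$ be the normalization of an integral closed curve in $X$, and let $f\in K(C)^\times$. We need to show that $\varphi(\nu_*\dv f)=0$. This is clear if $\nu(C)$ does not meet $U$. Otherwise $t\circ\nu$ extends to a morphism $\tau:C\to\PP^1_K$.

Let $Q$ be a closed point of $C$, with image $P$ in $X$. We claim that
$$
\varphi(\nu_*Q)=\deg(Q)\,\langle v(\tau(Q))\rangle \bmod\ell .
$$
If $P\in U$, this follows from $\nu_*Q=[K(Q):K(P)]\,P$. If $P\notin U$, then $P$ is not inert by (H1). Hence $Q$ is not inert either, and both sides vanish by Lemma \ref{points}. It is therefore enough to prove that $\ell$ divides the integer
$$
S=\sum_{Q}\ord_Q(f)\deg(Q)\,\langle v(\tau(Q))\rangle .
$$

If the image of $\tau$ is a closed point, then $S$ is a rational multiple of $\deg(\dv f)$, so $S=0$.

Assume now that $\tau$ is finite, and let $h\in K(T)^\times$ be the norm of $f$. We have $\tau_*\dv f=\dv h$ by \cite[Proposition 1.4]{Fu}, so Lemma \ref{jensen} gives
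$$S=v_b(h)-v_a(h).$$
Let $c\in\{a,b\}$. The valuation $v_c$ is discrete and $K(C)/K(T)$ is finite and separable. Hence
\begin{equation}\label{normformula}
v_c(h)=\sum_{w\mid v_c}[\kappa_w:k(u)]\,\ord_w(f).
\end{equation}
Here $w$ runs over the extensions of $v_c$ to $K(C)$, the field $\kappa_w$ is the residue field of $w$, and $\ord_w$ is the multiple of $w$ with value group $\Z$.

Each $(K(C),w)$ is a valued extension of $K$. The generic point of $C$ defines a point $Q\in U(K(C))$ with $t(Q)=T$, and $w(T)=c$. If $\kappa_w$ is inert, (H2) therefore says that $u\in k^\times\cdot\Nm(\kappa_w'^\times)$. So Lemma \ref{degree} applies to every $w$, inert or not, and all the residue degrees in \eqref{normformula} are divisible by $\ell$. Thus $\ell$ divides $v_a(h)$ and $v_b(h)$, and hence $S$.
\end{proof}

\section{Hypersurfaces}
We now verify (H1) and (H2) for hypersurfaces whose equation is close to the sum of a norm form and $\pi$ times a binary form. This will give Theorems \ref{main1} and \ref{main3}.

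\subsection{Normic forms}
Let $d$ be a positive multiple of $\ell$, and let $x=(x_1,\dots,x_n)$.

\begin{definition}
A form $A\in\so_K[x]$ of degree $d$ is \emph{$\ell$-normic} if its reduction is the norm of a form $Z\in k'[x]$ of degree $d/\ell$ with the following property: for every inert field $\kappa$ and every nonzero $\xi\in\kappa^n$, the element $Z(\xi)$ of $\kappa'$ is nonzero.
\end{definition}

\begin{lemma}\label{existence}
{\rm (i)} If $n\leq\ell^s$ and $\ell^s$ divides $d$, with $s\geq1$, there is an $\ell$-normic form of degree $d$ in $n$ variables.

{\rm (ii)} A ternary cubic form over $\so_K$ is $3$-normic if and only if its reduction has no nontrivial zero in $k^3$.
\end{lemma}
\begin{proof}
For (i), let $k''\supset k'$ be the extension of $k$ of degree $\ell^s$. Choose $\omega_1,\dots,\omega_n\in k''$ linearly independent over $k$, and set
$$Z=\Nm_{k''/k'}(\omega_1x_1+\cdots+\omega_nx_n)^{d/\ell^s}.$$
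Let $\kappa$ be inert. The image of the absolute Galois group of $\kappa$ in the cyclic $\ell$-group $\Gal(k''/k)$ surjects onto $\Gal(k'/k)$, so it is the whole group. Hence $\kappa\otimes_kk''$ is a field. If $\xi\neq0$, the element $\sum\xi_i\otimes\omega_i$ of this field is nonzero, and so is $Z(\xi)$. Any lift of the norm of $Z$ is therefore $\ell$-normic.

For (ii), the condition is necessary because $k$ is inert. Conversely, assume that the plane cubic over $k$ defined by the reduction has no rational point. A geometrically irreducible plane curve of degree $\leq3$ over a finite field always has a rational point. For a conic this is Chevalley--Warning, for a smooth cubic it follows from Hasse's bound, and for a singular cubic one takes the unique singular point. So no geometric component of our cubic is defined over $k$, and the cubic consists of three conjugate lines defined over $k'$. They are not concurrent, as their common point would be rational. Every element of $k^\times$ is a norm from $k'$, so the reduction is the norm of a linear form whose coefficients are linearly independent over $k$. We are then in the situation of (i).
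\end{proof}

\begin{lemma}\label{normic}
Let $A$ be $\ell$-normic of degree $d$. Let $(F,w)$ be an inert valued extension with residue field $\kappa$, and let $x\in F^n$ be nonzero. Then:

{\rm (i)} $w(A(x))=d\,w(x)$;

{\rm (ii)} if $w(A(x))=\ell$, the residue class of $\pi^{-\ell}A(x)$ belongs to $\Nm(\kappa'^\times)$.
\end{lemma}
\begin{proof}
Write $x=\lambda\xi$ with $\lambda\in F^\times$ and $w(\xi)=0$. The residue class of $A(\xi)$ is $\Nm(Z(\bar\xi))\neq0$, which gives (i). If $w(A(x))=\ell$, then $\mu=\lambda^{d/\ell}/\pi$ is a unit, and $\pi^{-\ell}A(x)=\mu^\ell A(\xi)$ reduces to $\Nm(\bar\mu Z(\bar\xi))$.
\end{proof}

\subsection{The characters attached to pairs of roots}
Let $y=(y_1,y_2)$. Consider a hypersurface $X\subset\PP^{n+1}_K$ with equation
\begin{equation}\label{hyp}
A(x)+\pi B(y)+\pi^{\ell+1}G(x,y)=0,
\end{equation}
where $A,B,G$ are forms of degree $d$ over $\so_K$ such that:

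$\bullet$ $A$ is $\ell$-normic and $G(0,y)=0$;

$\bullet$ $B$ has roots $P_0,\dots,P_m\in\PP^1(K)$, $m\geq2$, with pairwise distinct reductions;

$\bullet$ the reductions of $P_1,\dots,P_m$ are simple roots of the reduction of $B$.

\noindent We view the $P_i$ as rational points of $X$ on the line $x=0$.

\begin{proposition}\label{hypersurface}
Let $i\neq j$ be two elements of $\{1,\dots,m\}$. There is a homomorphism $\varphi_{ij}:\CH_0(X)\to\Z/\ell$ such that
$$
\varphi_{ij}(P_i)=-1,\quad \varphi_{ij}(P_j)=1,\quad \varphi_{ij}(P_h)=0\ \text{ if $h\neq i,j$}.
$$
Consequently, $A_0(X)$ surjects onto $(\Z/\ell)^{m-1}$.
\end{proposition}
\begin{proof}
After a change of the variables $y$ by an element of ${\rm GL}_2(\so_K)$, we may assume that $P_i=(0:1)$ and $P_j=(1:0)$. Then $B=y_1y_2B_1$, and $B_1(0,1)$ and $B_1(1,0)$ are units. We apply Proposition \ref{key} with
$$U=X\setminus\{y_1=y_2=0\},\quad t=y_1/y_2,\quad a=1-\ell,\quad b=\ell-1 .$$

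Let $(F,w)$ be an inert valued extension and let $(x:y)\in X(F)$. We claim that
\begin{equation}\label{small}
w(x)>w(y).
\end{equation}
If not, then $x\neq0$ and $A(x)$ has valuation $d\,w(x)$ by Lemma \ref{normic}. The other two terms of \eqref{hyp} have valuation at least $1+d\,w(x)$, which is absurd. In particular $y\neq0$, and (H1) follows by taking for $F$ the residue field of an inert closed point.

Let us check (H2) for $c=b$. We scale the coordinates so that $y=(t,1)$, with $w(t)=\ell-1>0$. By \eqref{small}, all the coordinates are integral. Equation \eqref{hyp} becomes
$$
\pi^{-\ell}A(x)=-\pi^{-b}t\,B_1(t,1)-\pi\, G(x,t,1).
$$
The right side is a unit, congruent to $-B_1(0,1)\,\pi^{-b}t$ modulo the maximal ideal. By Lemma \ref{normic} (ii), the class of $\pi^{-b}t$ lies in $k^\times\cdot\Nm(\kappa'^\times)$. For $c=a$, we exchange $y_1$ and $y_2$. This gives the same conclusion for $\pi^{-b}t^{-1}$, and hence for its inverse $\pi^{-a}t$.

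So \eqref{defphi} defines a homomorphism $\varphi_{ij}$ on $\CH_0(X)$. The function $t$ vanishes at $P_i$, has a pole at $P_j$, and takes unit values at the other $P_h$. The values of $\varphi_{ij}$ at these points are thus $b$, $a$ and $0$ modulo $\ell$, as stated.

Finally, for $1\leq i,h\leq m-1$, we have $\varphi_{im}(P_0-P_h)=1$ if $i=h$, and $\varphi_{im}(P_0-P_h)=0$ otherwise. Hence $(\varphi_{im})_{1\leq i\leq m-1}$ maps $A_0(X)$ onto $(\Z/\ell)^{m-1}$.
\end{proof}

\subsection{Proofs of Theorems \ref{main1} and \ref{main3}}
\subsubsection{Cubic threefolds}
Let $A$ and $X$ be as in Theorem \ref{main1}. The partial derivatives of $A$ vanish simultaneously only at $x=0$, and those of $B=y_1y_2(y_1+y_2)$ only at $y=0$. So $X$ is smooth. The form $A$ is $3$-normic by Lemma \ref{existence} (ii). We apply Proposition \ref{hypersurface} with $\ell=3$, $G=0$, and
$$P_0=(1:-1),\quad P_1=(0:1),\quad P_2=(1:0).$$
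The homomorphism $\varphi_{12}$ takes the values $0,-1,1$ at these points. Since $R$-equivalent points are rationally equivalent, this proves Theorem \ref{main1}.

The lifts to $\so_K$ of the norm form of $k'/k$ are Zariski dense in the space of ternary cubics. So some of them are smooth, and forms $A$ as in the theorem exist.

\subsubsection{The example}
Let $A$ be the ternary form of Example \ref{explicit}. It is invariant under cyclic permutations, and its values at $(1,0,0)$, $(1,1,0)$, $(1,1,1)$ are $1$, $3$, $7$. So it has no nontrivial zero modulo $2$.

To see that it is smooth, let $\zeta$ be a primitive cube root of unity and substitute
$$x_1=z_0+z_1+z_2,\quad x_2=z_0+\zeta^2z_1+\zeta z_2,\quad x_3=z_0+\zeta z_1+\zeta^2z_2 .$$
We obtain
$$7z_0^3+(4+3\zeta^2)z_1^3+(4+3\zeta)z_2^3+15z_0z_1z_2 .$$
In characteristic zero, the cubic $\alpha z_0^3+\beta z_1^3+\gamma z_2^3+\delta z_0z_1z_2$ is smooth as soon as $\alpha\beta\gamma$ and $27\alpha\beta\gamma+\delta^3$ are nonzero. Here these numbers are $91$ and $5832$.

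\subsubsection{Higher degrees}
Let $\ell,n,d,s$ be as in Theorem \ref{main3}, and set $m=\min(d,q+1)-1\geq2$. Lemma \ref{existence} (i) provides an $\ell$-normic form $A$. Choose $P_0,\dots,P_m\in\PP^1(K)$ with distinct reductions, and $d-m-1$ further distinct points in the residue class of $P_0$. Let $B$ be a primitive binary form of degree $d$ with these $d$ roots.

Let $H$ be any form of degree $d$ over $\so_K$, and let $M\geq \ell+1$. The form $A+\pi B+\pi^MH$ can be written as in \eqref{hyp}, with $B$ replaced by $B+\pi^{M-1}H(0,y)$. If $M$ is large, independently of $H$, Hensel's lemma shows that this binary form still has $d$ rational roots, with the same reductions as before. So Proposition \ref{hypersurface} applies. The forms $A+\pi B+\pi^MH$ fill a $p$-adic ball, which is Zariski dense in the space of all forms of degree $d$. The smooth ones therefore make up a nonempty open subset of this ball. This proves Theorem \ref{main3}.

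\section{Intersections of quadrics}
In this section $\ell=2$, and we prove Theorem \ref{main2}. The norm conditions on the two circles will now come from two different equations.

\subsection{The equations}
Let $N$ be the norm form of the unramified quadratic extension of $K$, written in an integral basis. It is a $2$-normic binary quadratic form. We take for coordinates on $\PP^{2r+1}$ the $r+1$ pairs $x^{(1)},\dots,x^{(r)}$ and $y=(y_1,y_2)$. Let $X$ be defined by
\begin{equation}\label{quadrics}
\begin{aligned}
N(x^{(1)})&=y_1(y_1+\pi^2y_2)+\pi^7G_1,\\
N(x^{(i)})&=y_2(y_1+y_2)+\pi^7G_i\qquad(2\leq i\leq r),
\end{aligned}
\end{equation}
where the $G_i$ are arbitrary quadratic forms over $\so_K$ in all the variables. These systems fill a $p$-adic ball in the space of $r$-tuples of quadratic forms. So we can choose the $G_i$ in such a way that $X$ is a smooth complete intersection. Set
$$U=X\setminus\{y_1=y_2=0\},\quad t=y_1/y_2,\quad a=-2,\quad b=4 .$$

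\begin{lemma}\label{check}
These data satisfy {\rm (H1)} and {\rm (H2)}.
\end{lemma}
\begin{proof}
Consider a point of $X$ with values in an inert valued extension $(F,w)$. Choose $i$ such that $w(x^{(i)})$ is minimal. If $w(x^{(i)})<w(y)$, the left side of the $i$-th equation has valuation $2w(x^{(i)})$ by Lemma \ref{normic}, and the right side has strictly larger valuation. This is impossible, so $w(y)\leq w(x^{(j)})$ for all $j$. In particular $y\neq0$, which gives (H1). Moreover, all the coordinates are integral once we scale them so that $w(y)=0$.

Assume that $w(t)=4$, and take $y=(\pi^4u,1)$ with $u$ a unit. The first equation becomes
$$N(\pi^{-3}x^{(1)})=u(1+\pi^2u)+\pi G_1 .$$
By Lemma \ref{normic} (i), the vector $\pi^{-3}x^{(1)}$ is integral. Reducing the equation, we see that the class of $u=\pi^{-4}t$ is a norm.

Assume that $w(t)=-2$, and take $y=(1,\pi^2u)$ with $u$ a unit. The second equation becomes
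$$N(\pi^{-1}x^{(2)})=u(1+\pi^2u)+\pi^5G_2 .$$
In the same way, the class of $u$ is a norm, and so is the class of $\pi^2t=u^{-1}$.
\end{proof}

\subsection{Two rational points}
By Proposition \ref{key} and Lemma \ref{check}, we have a homomorphism $\varphi:\CH_0(X)\to\Z/2$. We now find two points which it separates.

Take first $y=(\pi,1)$ and $x^{(1)}=\pi\xi$, and divide the first equation of \eqref{quadrics} by $\pi^2$. Take next $y=(\pi^4,1)$ and $x^{(1)}=\pi^3\xi$, and divide the first equation by $\pi^6$. In both cases we obtain a system of $r$ equations over $\so_K$, in the unknowns $\xi,x^{(2)},\dots,x^{(r)}$, whose reduction is
$$N(\xi)=N(x^{(2)})=\cdots=N(x^{(r)})=1 .$$
This is a product of $r$ norm one tori over $k$. It has a rational point, and its Jacobian matrix has rank $r$ everywhere. By Hensel's lemma, both systems have a solution in $\so_K$.

We get points $P,P'\in X(K)$ with $v(t(P))=1$ and $v(t(P'))=4$. Then $\varphi(P-P')=1$ in $\Z/2$, and Theorem \ref{main2} follows.

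\section{Cohomological invariants and number fields}
It remains to deduce the two corollaries of the introduction.

\subsection{Proof of Corollary \ref{cor1}}
For a smooth complete intersection of dimension $\geq3$ over a field of characteristic zero, the Brauer group comes from the ground field \cite[Appendix A]{PV}. So the pairing \eqref{pairing} is zero.

Poincar\'e duality and Tate's local duality combine to give a perfect pairing
$$
H^{2n}_{\text{\rm \'et}}(X,\mu_{\ell^m}^{\otimes n})\times H^2_{\text{\rm \'et}}(X,\mu_{\ell^m})\to\Z/\ell^m .
$$
The value of this pairing on the class of a zero-cycle $z$ and an element $\beta$ is the evaluation at $z$ of the image of $\beta$ in $\Br(X)$. That image is constant, so the class of $z$ vanishes whenever $\deg z=0$. On the other hand, we have constructed a homomorphism $\CH_0(X)\to\Z/\ell$ which is nonzero on $A_0(X)$. It factors through $\CH_0(X)/\ell^m$ for every $m\geq1$, and the corollary follows.

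\begin{remark}
On the threefold of Theorem \ref{main1}, the algebra $(K'/K,y_1/y_2)$ is ramified along two cones over the genus one curve $A=0$, with residue given by the constant extension $K'/K$. By Lemma \ref{normic}, this curve has no inert closed point. So the constant extension splits at all its closed points, although it does not split at the generic point. It is a completely split covering in the sense of Saito \cite{Sa}. This explains why the ramification is not seen by zero-cycles.
\end{remark}

\subsection{Proof of Corollary \ref{cor2}}
Let $E$ be a number field and $\mathfrak p$ a nonzero prime ideal of its ring of integers $\so_E$. Choose $\pi\in\mathfrak p\setminus\mathfrak p^2$. By Zariski density, there is a smooth ternary cubic form $A$ over $\so_E$ which lifts the norm form of the cubic extension of $\so_E/\mathfrak p$. The equation of Theorem \ref{main1} then defines a smooth cubic threefold over $E$, and the three points on the line $x=0$ are $E$-rational. No two of them are rationally equivalent over the completion $E_{\mathfrak p}$, so the same is true over $E$.

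\end{document}
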